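\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sm}{\mathsf m}

\title[Finite subrings, quotient singularities and NCCRs]{Finite subrings of regular local rings, quotient singularities and endomorphism rings}
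\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R\subset S$ be a module-finite pure extension of complete normal local domains with $S$ regular. Yasuda proved that $\End_R(S)$ is a noncommutative crepant resolution provided that it is Cohen-Macaulay, and asked whether this hypothesis is needed. We settle the question in equal characteristic. In characteristic zero the hypothesis always holds. This follows from a stronger result: a normal variety which is a finite image of a smooth one has only quotient singularities. In every positive characteristic there are counterexamples in all dimensions $\ge 3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subrings of regular local rings and NCCRs (Section \ref{sec-NCCR})}

Let $R$ be a normal local domain and $M$ a nonzero reflexive $R$-module. Following Van den Bergh \cite{VdB}, but without requiring $R$ to be Gorenstein, we call $\End_R(M)$ a \emph{NCCR} (noncommutative crepant resolution) if it is a CM (maximal Cohen-Macaulay) $R$-module and has finite global dimension. The model case is due to Auslander \cite{Aus}. If a finite group $G$ of invertible order acts on a regular local ring $T$ freely in codimension one, then $\End_{T^G}(T)$ is the skew group ring $T*G$, and this is a NCCR. Yasuda asked whether one can do without the group.

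\begin{prob}[{\cite[Problems 1.2 and 1.6]{Ya}}]\label{prob}
Let $R\subset S$ be a module-finite pure extension of complete Noetherian normal local domains of dimension $d$, with $S$ regular. Is $\End_R(S)$ CM? Is it a NCCR?
\end{prob}

He reduced the second question to the first.

\begin{thm}[{\cite[Theorem 2.6 and Corollary 2.11]{Ya}}]\label{thm-Yasuda}
In this situation, if $\End_R(S)$ is CM, then it is a NCCR, of global dimension $d$.
\end{thm}

The hypothesis holds when $d\le2$. Liedtke and Yasuda \cite{LY} verified it when $R=S^G$ for a finite linearly reductive group scheme $G$ acting freely in codimension one. We remove it in characteristic zero, where purity is automatic.

\begin{thm}\label{thm-NCCR}
Let $R\subset S$ be a module-finite extension of complete Noetherian normal local domains of dimension $d$ containing $\mathbb Q$, with $S$ regular.
\begin{enumerate}
\item $\End_R(S)$ is a NCCR, of global dimension $d$.
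\item Suppose that the residue field of $R$ is algebraically closed. Then there are a regular local ring $T$ with $R\subset T\subset S$ and a finite group $G$, acting on $T$ freely in codimension one, such that $R=T^G$. Moreover $\End_R(S)$ is a matrix ring over $T*G$.
\end{enumerate}
\end{thm}

\subsection{Finite images of smooth varieties (Sections \ref{sec-reduction}--\ref{sec-lines})}

Most of the paper is devoted to the geometric statement behind Theorem \ref{thm-NCCR}.

\begin{thm}\label{thm-main}
Let $f\colon X\to Y$ be a finite surjective morphism of varieties over an algebraically closed field of characteristic zero. If $X$ is smooth and $Y$ is normal, then $Y$ has quotient singularities.
\end{thm}

For surfaces this goes back to Brieskorn \cite{Br}. To our knowledge it is new in every dimension $\ge3$. The closest earlier results concern images of projective space, that is, the case of cones. Lazarsfeld \cite{La} proved that a smooth finite image of $\PP^n$ is $\PP^n$. Gurjar, Pradeep and Zhang \cite{GPZ} classified the Gorenstein images of $\PP^2$ up to one undecided surface, and stated conjectures for other surfaces.

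The proof has four steps. We first show that the singularity has a nontrivial $\Gm$-action, possibly with weights of both signs. Next, splittings of the Cartier operator modulo $p$ restrict the formal neighborhoods of $\Gm$-equivariant surfaces (Proposition \ref{prop-key}). This makes the family of affine lines of minimal growth smooth, and that family produces a map along which the jet algebra is trivial. Finally the smooth cover turns this trivialization into a quotient presentation.

Several ideas are borrowed. Obtaining a torus action from the Poincar\'e lemma is in the spirit of Saito \cite{Sa}, and the algebraization of the action follows Hauser and M\"uller \cite{HM}. Achinger, Witaszek and Zdanowicz \cite{AWZ} descended Frobenius liftings along finite maps and studied them on rational curves. The use of minimal curves is Mori's \cite{Mo}; Li and Zhou \cite{LZ} adapted it to orbifolds with ample tangent bundle. No such positivity is available here, and Proposition \ref{prop-key} takes its place.

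\subsection{Positive characteristic (Section \ref{sec-positive})}

Here the answer to Problem \ref{prob} is negative, and each of the two conditions defining a NCCR can fail.

\begin{thm}\label{thm-positive}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item For every $d\ge3$ there is an extension of $k$-algebras as in Problem \ref{prob} such that $\End_R(S)$ is not CM.
\item For every $d\ge4$ there is one such that $\End_R(S)$ has infinite global dimension.
\end{enumerate}
\end{thm}

We do not treat mixed characteristic.

\subsection{Convention}

A \emph{cover} of a normal henselian local domain is a finite extension by a normal domain. It is \emph{quasi-\'etale} if it is \'etale in codimension one. A variety has \emph{quotient singularities} if it is \'etale locally the quotient of a smooth variety by a finite group. In characteristic zero this means that its henselian local rings have regular quasi-\'etale covers. We write $\Omega^{[j]}$ for the sheaf of reflexive $j$-forms, and $\Omega$ for the cotangent bundle of a smooth space. The degree of a homogeneous element for a $\Gm$-action is called its \emph{weight}.

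\section{Reduction to a singularity with a torus action}\label{sec-reduction}

In Sections \ref{sec-reduction}--\ref{sec-lines} we prove Theorem \ref{thm-main}. By the Lefschetz principle we may work over $\CC$. We argue by induction on $n=\dim Y$, and assume $n\ge2$.

\subsection{Preliminaries}

Let $f\colon X\to Y$ be a finite surjection from a smooth variety to a normal one, in characteristic zero or in characteristic $p>\deg f$. The pullback and the trace of rational forms give maps
\begin{equation}\label{eq-trace}
\Omega_Y^{[j]}\xrightarrow{f^*}f_*\Omega_X^j\xrightarrow{\Tr}\Omega_Y^{[j]}
\end{equation}
whose composite is multiplication by $\deg f$. Indeed regularity can be checked in codimension one, where $f$ is \'etale locally the extraction of a tame root. Since $f$ is generically \'etale, these maps commute with the exterior derivative and, in characteristic $p$, with the Cartier operator.

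\begin{lem}\label{lem-finite}
In Theorem \ref{thm-main}, $Y$ has quotient singularities outside a finite set.
\end{lem}

\begin{proof}
We may assume $Y$ affine. Suppose that the closed set of non-quotient points contains a curve, and choose $Y\to\Aff^1$ nonconstant on it. The geometric generic fibers of $X$ and $Y$ are smooth and normal respectively. By induction the latter has quotient singularities. Spreading out, so does the preimage in $Y$ of a dense open subset of $\Aff^1$, a contradiction.
\end{proof}

Let $A\subset B$ be the henselizations of $Y$ and $X$ at corresponding closed points. By purity of the branch locus, every quasi-\'etale cover of $A$ embeds in $B$. So there is a largest one, and we must show that it is regular. It is again the henselization of a normal variety with a smooth finite cover. Replacing $A$ by it, we assume from now on that
\begin{center}
\emph{$A$ has no nontrivial quasi-\'etale cover,}
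\end{center}
and our goal is to prove that $A$ is regular.

We record three consequences. First, $\Cl(A)$ is torsion by the norm map, and a torsion class gives a cyclic quasi-\'etale cover. So $A$ is factorial. Second, let $\mu$ generate $\Omega^{[n]}_A$. Contraction with $\mu$ identifies $\Der(A)$ with $\Omega_A^{[n-1]}$, so $A$ and $\Der(A)$ are CM by \eqref{eq-trace}. Third, $\hat A$ has no nontrivial quasi-\'etale cover inside $\hat B$. Indeed the Galois closure of $B/A$ remains a domain after completion, so the covers of $\hat A$ inside $\hat B$ are completions of covers of $A$.

\subsection{The torus action}

\begin{lem}\label{lem-torus}
$A$ is the henselization of a normal affine variety with a nontrivial $\Gm$-action at a fixed point.
\end{lem}

\begin{proof}
We first construct a nontrivial continuous action on $\hat A$. The form $f^*\mu$ is exact over $\hat B$. Taking traces, we obtain a continuous derivation $\theta$ of $\hat A$ with $L_\theta\mu=d\iota_\theta\mu=\mu$. If $\theta(\fm)\not\subset\fm$, then $\hat A=A'[[t]]$ by Zariski's lemma, and we let $\Gm$ scale $t$.

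Suppose that $\theta(\fm)\subset\fm$. Choose $r_i\in\fm$ with $dr_1\wedge\dots\wedge dr_n=j\mu\ne0$. If $\theta$ were nilpotent on $\fm/\fm^2$, then $L_\theta^e(j\mu)=((1+\theta)^ej)\mu$ would tend to zero as $e\to\infty$. This is impossible, because $1+\theta$ would be bijective modulo every power of $\fm$. Hence the generalized eigenspaces of $\theta$ grade the rings $\hat A/\fm^e$ by a nonzero finitely generated subgroup of $\CC$. A nonzero homomorphism from this group to $\mathbb Z$ gives the action.

Write $A=\CC\langle\zeta_1,\dots,\zeta_m\rangle/(P)$, where the brackets denote algebraic power series and $P$ is a tuple of polynomials. Write also $\hat A=\CC[[z_1,\dots,z_m]]/(F)$ with the $z_j$ and $F_i$ homogeneous. The two presentations differ by a formal change of coordinates $\zeta=\zeta(z)$. Let $u(z)$ be a finite tuple of nonconstant monomials generating the weight zero part of $\CC[z]$. Each $F_i$ is a finite sum $\sum z^\alpha F_{i\alpha}(u(z))$, where the $z^\alpha$ have the weight of $F_i$ and $F_{i\alpha}\in\CC[[u]]$. The equality of ideals $(P(\zeta))=(F)$, read modulo $(u-u(z))$, is a finite polynomial system. Its unknowns are the $F_{i\alpha}\in\CC[[u]]$, together with $\zeta$ and some multipliers in $\CC[[u,z]]$.

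Popescu's nested approximation theorem \cite{Po} says that a formal solution of such a system can be approximated to any order by an algebraic solution in which the $F_{i\alpha}$ still depend only on $u$. For a close approximation, $\zeta$ is still a change of coordinates and the action on $\fm/\fm^2$ is unchanged. The $F_{i\alpha}$ lie in the ring $Q$ of an affine \'etale neighborhood of $u=0$. The graded ring $Q[z]/(u-u(z),F)$ has henselization $A$ at the origin. After inverting an element of weight zero it is a normal domain.
\end{proof}

From now on $Y=\Spec\cA$, with $\cA=\bigoplus_{i\in\mathbb Z}\cA_i$, denotes this variety, and $y$ denotes the fixed point. Every invariant open neighborhood of $y$ contains one of the form $\Spec\cA[1/e]$ with $e\in\cA_0$, and we shrink $Y$ in this way when convenient. Let $I^+$ and $I^-$ be the ideals generated by the elements of positive and of negative weight.

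\begin{lem}\label{lem-height}
If $I^+$ and $I^-$ both have height $\le1$ at $y$, then $A$ is regular.
\end{lem}

\begin{proof}
We may assume $I^+\neq0$. As $\cO_{Y,y}$ is factorial, after shrinking $Y$ we have $I^+\subset(g)$ for a homogeneous prime element $g$ vanishing at $y$. The weight of $g$ is positive, for otherwise elements of positive weight would be infinitely divisible by $g$. So $I^+=(g)$. Likewise $I^-=0$ or $I^-=(h)$. Repeated division shows that $\cA$ is generated over $\cA_0$ by $g$, or by $g$ and $h$. Hence
\[
\cA=\cA_0[g]\qquad\text{or}\qquad\cA=\cA_0[g,h]/(g^ah^b-u),
\]
where $g^ah^b$ is the smallest nonconstant monomial of weight zero and $u\in\cA_0$. (Each nonzero graded piece on the right is free of rank one over $\cA_0$, so there is no further relation.) In particular $Y\to\Spec\cA_0$ is flat with one-dimensional fibers.

Let $A_0$ be the henselization of $\cA_0$ at the image of $y$. A general hyperplane section of $B$ is regular and finite over $A_0$. So $A_0$ has a regular quasi-\'etale cover by induction. This cover splits over $A$, and hence embeds in $\hat A$. Its elements are integral over $A_0$, so they are $\Gm$-invariant and lie in $\hat A_0$. Therefore $A_0$ is regular. This proves the lemma unless we are in the second case and the divisor $u=0$ is singular at the image of $y$.

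In that case $u$ is reduced, because $g$ is prime. Let $\mathfrak j=(g^{a-1}h^b,g^ah^{b-1},\partial u)$ be the Jacobian ideal of the hypersurface $A$. In the exact sequence
\[
0\to\Der(A)\to A^{n+1}\to A\to A/\mathfrak j\to0
\]
the first three terms are CM. So the associated primes of $A/\mathfrak j$ have height $\le2$. But $g^{a-1}h^{b-1}$ is nonzero in $A/\mathfrak j$ and is killed by $(g,h,u,\partial u)$, an ideal of height $\ge3$. This is a contradiction.
\end{proof}

Inverting the action if necessary, we assume from now on that \emph{$I^+$ has height $\ge2$ at $y$.}

\subsection{The orbifold}\label{subsec-orbifold}

Fix homogeneous generators $r_j$ of $\cA$ which vanish at $y$, and let $b_j$ be their weights. The points attracted to $y$ form the cone $Y^+=V(r_j:b_j\le0)$. Let $U$ be the set of points other than $y$ at which $Y$ has a quotient singularity. It is open and invariant. By Lemma \ref{lem-finite} it contains a punctured neighborhood of $y$, and hence $Y^+\setminus\{y\}$.

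Let $\cU\to U$ be the canonical stack \cite{Vi}. It is a smooth separated Deligne--Mumford stack, \'etale locally of the form $[V/G]\to V/G$, and it is isomorphic to $U$ outside codimension two. Let $T$ be a regular scheme with a map to $U$. We use three standard facts on lifts to $\cU$.
\begin{enumerate}
\item[(a)] A lift defined outside codimension two extends to $T$.
\item[(b)] A lift defined outside a regular divisor $\pi=0$ extends after adjoining a root of $\pi$.
\item[(c)] An isomorphism of lifts over a dense open subset extends uniquely.
\end{enumerate}
Locally a lift is a $G$-torsor with an equivariant map to $V$. So (a) is purity and (b) is Abhyankar's lemma, while (c) holds because the diagonal of $\cU$ is finite. By (a) and (c), $\Gm$ acts on $\cU$, and the map from the punctured spectrum of $B$ to $U$ lifts to $\cU$.

\section{Jet algebras and Frobenius}\label{sec-jets}

\subsection{A criterion for regularity}

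For a morphism $g\colon T\to\cU$ from a scheme, the \emph{jet algebra} $J_g$ is the inverse limit of the pullbacks of the sheaves of principal parts of $\cU$. It is an augmented $\cO_T$-algebra, locally isomorphic to $\cO_T[[z_1,\dots,z_n]]$. Its augmentation ideal $\fm$ satisfies $\fm/\fm^2=g^*\Omega$, and its fiber at a closed point is the complete local ring of $\cU$ at the image point. Functions and forms on $\cU$ have Taylor expansions over $J_g$. We call $J_g$ \emph{trivial} if it is globally isomorphic to $\cO_T[[z_1,\dots,z_n]]$.

\begin{prop}\label{prop-criterion}
Let $q\ge2$, and let $\iota\colon\Aff^q\setminus0\to\cU$ be a morphism which induces a morphism $(\Aff^q,0)\to(Y,y)$. If $J_\iota$ is trivial, then $A$ is regular.
\end{prop}

\begin{proof}
The punctured spectrum of $B$ is finite and surjective over $\cU\times_Y\Spec A$. Pull it back by $\iota$ and normalize a dominant component. We obtain a normal local domain $D$, finite over $\cO^h_{\Aff^q,0}$, and a local homomorphism $B\to D$, such that the two maps from the punctured spectrum of $D$ to $\cU$ are isomorphic.

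Coordinates $x$ on $B$ trivialize its jet algebra. We pull both jet algebras back to the punctured spectrum of $D$ and take global sections. Since $D$ is normal of dimension $\ge2$, this gives homomorphisms
\[
\cO_{Y,y}\longrightarrow D[[z]]\longrightarrow D[[x]].
\]
The first is the Taylor expansion on $\cU$, the second is $D$-linear and augmented, and the composite is the Taylor expansion on $B$. Reducing modulo the maximal ideal of $D$, we factor the inclusion $\hat A\subset\hat B$ as
\[
\hat A\longrightarrow\CC[[z]]\longrightarrow\CC[[x]]=\hat B .
\]
The second map is finite, hence injective by dimension. So $\CC[[z]]$ is a cover of $\hat A$ inside $\hat B$.

Choose the generator $\mu$ over $\cO_{Y,y}$. It vanishes nowhere on $\cU$ near $y$. Its Taylor expansion is therefore $\epsilon\,dz_1\wedge\dots\wedge dz_n$, where the constant term of $\epsilon\in D[[z]]$ is invertible on the punctured spectrum of $D$. Hence $\epsilon$ is a unit. If $a_i\in\cO_{Y,y}$ and $da_1\wedge\dots\wedge da_n=j\mu$, then $\det(\partial a_i/\partial z_l)=j\epsilon$ in $D[[z]]$, and so also in $\CC[[z]]$. Thus the cover $\CC[[z]]$ is \'etale over the smooth locus of $Y$. It is quasi-\'etale, and therefore equal to $\hat A$.
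\end{proof}

\subsection{Splittings of the Cartier operator}

In characteristic $p$, a \emph{Cartier splitting} of a smooth space is a $p$-linear map $\xi\colon\Omega\to\Omega$ whose values are closed forms and which satisfies $C\xi=\mathrm{id}$, where $C$ is the Cartier operator. For every function $z$, the form $\xi(dz)-z^{p-1}dz$ is then locally exact.

\begin{lem}\label{lem-Cartier}
Spread out $Y$, $y$ and $\cU$, with the $\Gm$-action, over a sufficiently large finitely generated subring of $\CC$. In every geometric closed fiber, over an invariant open neighborhood of $Y^+$, the stack $\cU$ has a Cartier splitting which multiplies weights by $p$.
\end{lem}

\begin{proof}
Realize $A\subset B$ by a finite surjection $f\colon X\to Y_1$, where $Y_1$ is an \'etale neighborhood of $y$ and $X$ has \'etale coordinates $x_i$. Spread these out too, and invert $(\deg f)!$. In a closed fiber, $\xi_X(dx_i)=x_i^{p-1}dx_i$ defines a Cartier splitting of $X$. Let $Z^{[1]}\subset\Omega^{[1]}$ be the sheaf of closed forms. By \eqref{eq-trace}, the map $(\deg f)^{-1}\Tr\circ\,\xi_X\circ f^*$ is a section of
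\[
C\colon F_*Z^{[1]}\longrightarrow\Omega^{[1]}
\]
on $Y_1$. This map of coherent sheaves commutes with \'etale base change. By faithful flatness it has a section over $\cO_{Y,y}$.

On $Y$ it is a homogeneous map of graded modules, if the weights in the source are divided by $p$. The locus where it has a section is open and invariant. So there is a section over some $\Spec\cA[1/e]$ with $e\in\cA_0$ and $e(y)\ne0$, and this open set contains $Y^+$. The weight zero component of a section is again a section. On the smooth locus it is a map of vector bundles $F^*\Omega\to\Omega$, and it extends to $\cU$ across codimension two.
\end{proof}

\subsection{Equivariant surfaces}

Let $\Sigma=\Spec\CC[s,t]$, where $s$ and $t$ have positive weights, and let $\Sigma^\circ=\Sigma\setminus0$. With $\Pi=(st)^{-1}\CC[s^{-1},t^{-1}]$ we have
\begin{equation}\label{eq-Cech}
\CC[s^{\pm1},t^{\pm1}]=\bigl(\CC[s^{\pm1},t]+\CC[s,t^{\pm1}]\bigr)\oplus\Pi .
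\end{equation}
Thus $H^0(\Sigma^\circ,\cO)=\CC[s,t]$ has nonnegative weights, and $H^1(\Sigma^\circ,\cO)=\Pi$ has negative weights. Every equivariant vector bundle on $\Sigma^\circ$ is free with a homogeneous basis, because reflexive $\CC[s,t]$-modules are free.

\begin{defn}
An \emph{equivariant surface} is a $\Gm$-equivariant morphism $g\colon\Sigma^\circ\to\cU$ whose image in $Y$ lies in $Y^+$. Its \emph{weights} $w_1,\dots,w_n$ are those of a homogeneous basis of $g^*\Omega$.
\end{defn}

Lift such a basis to homogeneous coordinates $z_i$ of $J_g$ over $\{s\neq0\}$, and $z_i'$ over $\{t\ne0\}$. On the overlap,
\begin{equation}\label{eq-transition}
z_i'=z_i+\sum_{|\alpha|\ge2}c_{i\alpha}z^\alpha,
\end{equation}
where $c_{i\alpha}$ has weight $w_i-w\cdot\alpha$. By \eqref{eq-Cech} we can correct the coordinates order by order so that all $c_{i\alpha}$ lie in $\Pi$. We then call the coordinates \emph{normal}.

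\begin{prop}\label{prop-key}
Take normal coordinates along an equivariant surface. If $w_i\le0$ and $c_{i\alpha}\ne0$, then $z^\alpha$ involves a variable of weight $\le0$, and
\[
\sum_{j:\,w_j\le0}\alpha_jw_j\le w_i .
\]
\end{prop}

\begin{proof}
Suppose not, and choose a counterexample $(i,\alpha)$ with $m=|\alpha|$ minimal. Put
\[
a=-w_i,\qquad K=\{j:w_j\le-a\},\qquad r=\sharp K,\qquad w_K=\sum_{j\in K}w_j .
\]
Let $v_j=1$ if $j\in K$, let $v_j=-w_j/a$ if $-a<w_j<0$, and let $v_j=0$ otherwise. Then $v_j<1$ for $j\notin K$. The choice of $(i,\alpha)$ gives
\begin{equation}\label{eq-v}
v\cdot\alpha<1,\qquad\text{and}\qquad v\cdot\beta\ge v_j\quad\text{if $c_{j\beta}\ne0$ and $|\beta|<m$}.
\end{equation}
In particular $z^\alpha$ involves no variable indexed by $K$.

Spread out the surface and the coordinates up to order $m$. Pass to a fiber as in Lemma \ref{lem-Cartier} in which $p>m$ and $c_{i\alpha}\ne0$. There we extend the coordinates homogeneously to all orders, in any way.

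\emph{Step 1: a global form.} The Cartier splitting induces a $p$-linear map $\xi$ on the differentials of $J_g$ relative to $\Sigma^\circ$. Since $dz_j'\equiv dz_j$ modulo $\fm$, we have $\xi(dz_j')\equiv\xi(dz_j)$ modulo $\fm^{[p]}=(z_1^p,\dots,z_n^p)$. Therefore
\[
\Theta=\bigwedge_{j\in K}\xi(dz_j)\pmod{\fm^{[p]}}
\]
is a relative $r$-form defined over all of $\Sigma^\circ$. It has weight $pw_K$.

A basis for these forms consists of the monomials $\sm=z^\beta dz_I$ with $\sharp I=r$ and all $\beta_j<p$. Attach to $\sm$ the vector $\beta+\mathbf1_I\in\{0,\dots,p\}^n$. Let the \emph{order} $|\sm|$ be the sum of its entries, and let $w(\sm)$ and $v(\sm)$ be its scalar products with $w$ and $v$. Write
\[
\Theta=\sum a_\sm\sm=\sum a'_\sm\sm'
\]
in the two charts. The coefficients have weight $pw_K-w(\sm)$.

In each fiber $\Theta$ differs from $\bigwedge_{j\in K}z_j^{p-1}dz_j$ by an exact form, and an exact form does not contain this monomial. So this monomial has coefficient $1$. Hence the least order $\delta$ occurring in $\Theta$ satisfies $\delta\le pr$.

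\emph{Step 2: the leading part.} We claim that
\begin{equation}\label{eq-global}
a_\sm=a'_\sm\neq0\quad\Longrightarrow\quad v(\sm)\ge\delta .
\end{equation}
Such a coefficient is a global function, so $w(\sm)\le pw_K$. If $a=0$, this forces $\sm$ to involve only variables indexed by $K$, and then $v(\sm)=|\sm|\ge\delta$. If $a>0$, then $w_j+av_j$ is $\le0$ on $K$ and $\ge0$ off $K$. Hence $w(\sm)+av(\sm)\ge pw_K+apr$, and $v(\sm)\ge pr\ge\delta$. This proves \eqref{eq-global}.

For $|\sm|=\delta$ we have $a_\sm=a_\sm'$. If this coefficient is nonzero, then $\sm$ involves only variables indexed by $K$, by \eqref{eq-global}. So $w(\sm)\ge pw_K$, and $a_\sm$ is a constant. Thus the part of $\Theta$ of order $\delta$ is $P\,dz_K$, where $P\ne0$ is a homogeneous polynomial in the $z_j$, $j\in K$, with constant coefficients and exponents $<p$.

\emph{Step 3: comparison of the charts.} Substitute \eqref{eq-transition} into $\sum a'_\sm\sm'$. Each use of a term $c_{j\beta}z^\beta$ raises the order by $|\beta|-1$. If $|\beta|<m$, it does not lower $v$, by \eqref{eq-v}. It follows by induction on the order that
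\[
a_\sm=a_\sm'=0\qquad\text{if $v(\sm)<\delta$ and $|\sm|<\delta+m-1$}.
\]
Indeed no nonzero term of lower order contributes to such an $\sm$. So $a_\sm=a_\sm'$, and \eqref{eq-global} applies.

Now let $v(\sm)<\delta$ and $|\sm|=\delta+m-1$. The only contribution to $\sm$ from lower orders comes from $P\,dz_K$, with a single use of a term of order $m$. Hence $a_\sm-a'_\sm$ is the coefficient of $\sm$ in the Lie derivative
\[
L_c(P\,dz_K),\qquad c=\sum_jc_j\frac{\partial}{\partial z_j},\quad c_j=\sum_{|\beta|=m}c_{j\beta}z^\beta .
\]
This coefficient lies in $\Pi$, so it vanishes by \eqref{eq-Cech}.

Choose $l$ with $\alpha_l>0$; then $l\notin K$. The component of $dz_l\wedge dz_{K\setminus\{i\}}$ in $L_c(P\,dz_K)$ is $\pm P\,\partial c_i/\partial z_l$. Let $P_\eta z^\eta$ be a nonzero term of $P$, and take
\[
\sm=z^\eta\,(z^\alpha/z_l)\,dz_l\wedge dz_{K\setminus\{i\}} .
\]
Its order is $\delta+m-1$, and $v(\sm)=\delta-1+v\cdot\alpha<\delta$. Since $P$ involves only variables in $K$ and $z^\alpha$ involves none, its coefficient is $\pm P_\eta\alpha_lc_{i\alpha}$. This is nonzero because $\alpha_l\le m<p$, a contradiction.
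\end{proof}

\section{Lines of minimal growth}\label{sec-lines}

In this section we construct a morphism to which Proposition \ref{prop-criterion} applies.

\subsection{Existence of lines}

A \emph{line} is a morphism $\gamma\colon\Aff^1\to\cU$ which induces a nonconstant map to $Y^+$. Its \emph{growth} is $\max_{b_j>0}\deg(\gamma^*r_j)/b_j$. The next lemma is an algebraic form of the Zalcman--Brody rescaling argument.

\begin{lem}\label{lem-rescale}
Let $\varphi\colon\Spec\CC[[\pi,t]]\to Y$ send the closed point to $y$, and put $\varphi_j=\varphi^*r_j$. Suppose that over $\{\pi\neq0\}$ the map $\varphi$ lifts to $\cU$ and the $\varphi_j$ with $b_j>0$ have no common zero. If
\[
\nu=\min_{b_j>0}\ord_t\varphi_j(0,t)/b_j
\]
is finite, then there is a line of growth $\le\nu$.
\end{lem}

\begin{proof}
For a Puiseux series $t_0$ in $\pi$ of positive valuation, consider the number $\min_{b_j>0}\val\varphi_j(\pi,t_0)/b_j$. By Weierstrass preparation, the nonzero $\varphi_j$ have finitely many roots. Replacing $t_0$ by the nearest of these roots does not decrease the number. So it attains a maximum $\rho_0$, which is finite because there is no common zero. Fix $t_0$ where the maximum is attained.

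For rational $\varepsilon\ge0$ put
\[
\rho(\varepsilon)=\min_{b_j>0}\val\varphi_j(\pi,t_0+\pi^\varepsilon t)/b_j ,
\]
where $\val$ of a series in $t$ is the least valuation of its coefficients. The function $\rho$ is concave and piecewise linear. It has value $0$ and slope $\nu$ at $0$, and it equals $\rho_0>0$ for large $\varepsilon$. Let $\varepsilon>0$ be the first point where it equals $\rho_0$, and set
\[
\psi_j=\pi^{-b_j\rho_0}\varphi_j(\pi,t_0+\pi^\varepsilon t).
\]
For suitable $e$, these elements define a morphism $\psi$ to $Y$ from the spectrum of the $\pi$-adic completion of $\CC[[\pi^{1/e}]][t]$.

On the special fiber $\Aff^1$, the $\psi_j$ with $b_j\le0$ vanish. The others have no common zero there, by the maximality of $\rho_0$. So the special fiber maps to $Y^+\setminus\{y\}$. Its growth is the left slope of $\rho$ at $\varepsilon$, which lies in $(0,\nu]$. The generic fiber of $\psi$ is a $\Gm$-translate of a restriction of $\varphi$, so it lifts to $\cU$. By \S\ref{subsec-orbifold}(b) the special fiber lifts too.
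\end{proof}

Since $I^+$ has height $\ge2$, a general formal plane in $\Spec\hat B$ meets $V(I^+)$ only in the closed point. Lemma \ref{lem-rescale} applies to it, so lines exist. Growths have bounded denominators, so we can choose a line $\gamma$ of minimal growth.

We may multiply all weights on $Y$ by a positive integer. After doing so, $\gamma$ has growth $1/\ell$ for an integer $\ell$. Give $s$ and $t$ the weights $1$ and $\ell$. Then $g(s,t)=s\cdot\gamma(t/s^\ell)$ is an equivariant map $\{s\ne0\}\to\cU$. The induced map to $Y$ extends to $\bar g\colon\Sigma\to Y^+$ with $\bar g^{-1}(y)=0$. We replace $s$ by a root, and multiply $\ell$ and the weights on $Y$ accordingly. By \S\ref{subsec-orbifold}(b) and (c), $g$ then extends to an equivariant surface.

\subsection{The family of minimal lines}

Consider the equivariant morphisms $h\colon\Sigma^\circ\to\cU$ together with an equivariant isomorphism between $h$ and $g$ over $\{s=0\}$. They are all equivariant surfaces. By \cite[Theorem 1.2]{HR}, morphisms from a proper stack to a quasi-separated stack of finite type with affine stabilizers form a quasi-separated algebraic stack, locally of finite type. We apply this to morphisms from $[\Sigma^\circ/\Gm]$, and from its closed substack $s=0$, to $[\cU/\Gm]$ and to $B\Gm$. It follows that our objects form such a stack. They have no automorphisms, since the diagonal of $\cU$ is finite and unramified and $\Sigma^\circ$ is connected. So they form an algebraic space, which is separated by \S\ref{subsec-orbifold}(c). Let $\cH$ be its connected component containing $g$.

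\begin{lem}\label{lem-smooth}
The space $\cH$ is smooth. Let $h\in\cH$ have weights $w_i$ and normal coordinates $z_i,z_i'$. The coordinates with $w_i\le0$ vanish on every infinitesimal deformation of $h$ in $\cH$, and
\[
T_h\cH=\bigoplus_{w_i>0}\bigl(s\,\CC[s,t]\bigr)_{w_i}\frac{\partial}{\partial z_i}.
\]
\end{lem}

\begin{proof}
A deformation over an Artin local algebra $(\Lambda,\mathfrak n)$ is given by elements
\[
\phi_i\in\mathfrak n\otimes\CC[s^{\pm1},t]_{w_i},\qquad\phi_i'\in\mathfrak n\otimes\bigl(s\,\CC[s,t^{\pm1}]\bigr)_{w_i}
\]
satisfying \eqref{eq-transition}. The description of $T_h\cH$ follows. Suppose that all $\phi_i,\phi'_i$ with $w_i\le0$ vanish modulo $\mathfrak n^e$. By Proposition \ref{prop-key}, $\phi_i\equiv\phi_i'$ modulo $\mathfrak n^{e+1}$ for these $i$. Since $s\,\CC[s,t]$ has only positive weights, they vanish modulo $\mathfrak n^{e+1}$. Hence they are zero.

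To lift the deformation along a small extension, keep these elements zero and lift the others arbitrarily. The equations with $w_i\le0$ hold by Proposition \ref{prop-key}. The error in the other equations can be absorbed, because a monomial $s^at^b$ of positive weight has $b\ge0$ or $a\ge1$.
\end{proof}

Let $\Gamma$ be the group of automorphisms $(s,t)\mapsto(cs,t+as^\ell)$ of $\Sigma$. It commutes with $\Gm$ and fixes $\{s=0\}$ pointwise, so it acts on $\cH$. We write
\[
(c\cdot h)(s,t)=h(cs,t),\qquad(a*h)(s,t)=h(s,t+as^\ell),\qquad\ev(h)=h(1,0).
\]

Let $H$ be the affine scheme of equivariant maps $\Sigma\to Y^+$ which agree with $\bar g$ on $\{s=0\}$. The action of $c$ contracts $H$ to the map $\bar g(0,t)$, and the action of $a$ is free. The natural map $\cH\to H$ has discrete fibers. Indeed, along a curve in a fiber the maps to $\cU$ have derivative zero, because the charts of $\cU$ are quasi-finite over $U$.

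Let $N$ be the normalization, in the function field of $\cH$, of the closure of the image of $\cH$. It is an affine variety with a $\Gamma$-action, and $c$ contracts it to a single point $0$. By Zariski's main theorem $\cH$ is an open subscheme of $N$. Let $L\cong\Aff^1$ be the orbit $\{a*0\}$.

\begin{lem}\label{lem-proper}
We have $\cH=N\setminus L$, and $\ev\colon N\to Y$ is finite. Put $q=\dim\cH$. Then $q\ge2$, and every $h\in\cH$ has exactly $q$ positive weights, all of them $\le\ell$.
\end{lem}

\begin{proof}
Take a point of $N$ with image $\bar h\in H$, and an arc through it with generic point in $\cH$. Suppose that $\bar h(1,a)=y$ for some $a$. Apply Lemma \ref{lem-rescale} to the arc, near $(s,t)=(1,a)$. By the minimality of the growth, each polynomial $r_j(\bar h(1,t))$ vanishes at $a$ to order $\ge b_j/\ell$. Its degree is $\le b_j/\ell$. Hence $\bar h(s,t)=\bar g(0,t-as^\ell)$, and the point is $(-a)*0\in L$.

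If there is no such $a$, then $\bar h$ maps $\Sigma^\circ$ to $U$. By \S\ref{subsec-orbifold}(b) and (c), the arc lifts to $\cH$ after a ramified base change. Thus $N\setminus L\subset\cH$. The points of $L$ are not in $\cH$, since the corresponding curves meet $y$. We have also shown that $\ev^{-1}(y)=\{0\}$. As $\ev\colon N\to Y^+$ is an equivariant map of cones, it is finite.

The image under $\ev$ of the $\Gamma$-orbit of $g$ is a surface, so $q\ge2$. By Lemma \ref{lem-smooth}, $q=\sum_{w_i>0}\lceil w_i/\ell\rceil$. By the same lemma, $\ev$ maps the formal neighborhood of $h$ into a smooth formal germ of dimension $\sharp\{i:w_i>0\}$. Since $\ev$ is quasi-finite, $q$ is at most this number. The last assertion follows.
\end{proof}

In particular $T_h\cH$ has the basis $s^{w_i}\partial/\partial z_i$, $w_i>0$.

Let $G\colon\cH\times\Sigma^\circ\to\cU$ be the universal map and put $\cE=G^*\Omega$. Let $V$ be the cotangent space of $\cU$ at $g(0,1)$. The restriction of $\cE$ to $\cH\times\{(0,1)\}$ is $\cO_\cH\otimes V$.

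\begin{lem}\label{lem-filtration}
For $a\le0$, the sections of weight $\le a$, taken locally over $\cH$, generate a subbundle $\cE_a\subset\cE$. Its restriction to $\cH\times\{(0,1)\}$ is a constant subspace $V_a\subset V$. Each $\cE_a/\cE_{a-1}$ has a global $\Gamma$-invariant frame.
\end{lem}

\begin{proof}
Consider an infinitesimal deformation of $h\in\cH$. Differentiate \eqref{eq-transition} and set the coordinates of weight $\le0$ equal to zero. By Proposition \ref{prop-key}, if $w_i\le0$, then $dz_i'$ is a combination of the $dz_j$ with $w_j\le w_i$. So the $dz_j$ with $w_j\le a$ span a subbundle of the pullback of $\Omega$ on the deformation. Over $s=0$ the deformation is trivial, and this subbundle is constant.

The quotient by this subbundle has no sections of weight $\le a$. Moreover $H^1(\Sigma^\circ,\cO)$ has negative weights. So each successive quotient of these subbundles is free on its sections of weight $a$, and these sections lift to the subbundle. Hence the subbundle is exactly the subsheaf generated by the sections of weight $\le a$. The first two assertions now follow from the theorem on formal functions for the proper map $\cH\times[\Sigma^\circ/\Gm]\to\cH$.

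Restriction to $(0,1)$ identifies the weight $a$ sections of $\cE_a/\cE_{a-1}$ with $\cO_\cH\otimes V_a/V_{a-1}$. So a basis of $V_a/V_{a-1}$ extends uniquely to a frame of weight $a$. This frame is $\Gamma$-invariant by uniqueness, since $\Gamma$ fixes $(0,1)$.
\end{proof}

\subsection{Triviality of the jet algebra}

\begin{prop}\label{prop-q3}
If $q\ge3$, then $A$ is regular.
\end{prop}

\begin{proof}
\emph{Step 1: $N$ is an affine space.} Let $w_i$ and $z'_i$ be the weights and normal coordinates of $g$. The $z_i'$ specialize to formal coordinates $\zeta_i$ of $\cU$ at $g(0,1)$. They are eigenfunctions of the stabilizer $\mu_\ell$ of $(0,1)$. For $w_i>0$, let $\tau_i(h)$ be the coefficient of $s^{w_i}$ in $\zeta_i(h(s,1))$. This is a regular function on $\cH$, of weight $w_i$ for the action of $c$. Since $L$ has codimension $\ge2$, we obtain a morphism $\tau\colon N\to\Aff^q$.

Take a nonzero tangent vector of $\cH$ at $h$ and restrict it to $t=1$. Its leading term is $s^w\vartheta$, where $0<w\le\ell$ and $\vartheta$ is a nonzero tangent vector at $g(0,1)$. By Lemma \ref{lem-filtration}, $\vartheta$ annihilates $V_0$. So $\vartheta(\zeta_i)\ne0$ for some $i$ with $w_i>0$. By $\mu_\ell$-equivariance $w_i\equiv w$ modulo $\ell$, and hence $w_i=w$. Thus $d\tau_i$ does not kill the tangent vector. It follows that $\tau$ is \'etale on $\cH$.

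The function $\tau_i(a*h)$ has weight $w_i\le\ell$, where $a$ has weight $\ell$. Therefore $\tau(a*h)=\tau(h)+a\mathbf v$ for a constant vector $\mathbf v$. We have $\mathbf v\ne0$, because $\tau$ is \'etale and the action of $a$ is free. So $\tau$ is injective on $L$. The set $\tau^{-1}(0)\cap\cH$ is finite and invariant under $c$, hence empty. Thus $\tau^{-1}(0)=\{0\}$, and $\tau$ is finite. It is \'etale in codimension one, so it is an isomorphism by purity.

\emph{Step 2: the cotangent bundle is trivial.} By \S\ref{subsec-orbifold}(a), $\ev\colon\cH\to\cU$ extends to $\iota\colon N\setminus0\to\cU$. Put $E=\iota^*\Omega$. Consider the surjective morphism
\[
\beta\colon\cH\times\Sigma^\circ\to N\setminus0,\qquad\tau(\beta(h,s,t))=(s^{w_i}\tau_i(h))_i+t\mathbf v .
\]
For $s\ne0$ we have $\beta(h,s,t)=t*(s\cdot h)$. So over this open set $\beta$ is a $\Gamma$-torsor over $\cH$, and $G\cong\iota\circ\beta$. The isomorphism extends everywhere by \S\ref{subsec-orbifold}(c). Hence $\cE=\beta^*E$.

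We show by increasing induction on $a\le0$ that $\cE_a=\beta^*E_a$ for a subbundle $E_a\subset E$ with $E_a/E_{a-1}$ trivial. We start with $\cE_a=0$ for $a\ll0$. The invariant frame of $\cE_a/\cE_{a-1}$ descends to sections of $E/E_{a-1}$ on $\cH$. These extend across $L\setminus0$, which has codimension $\ge2$. They are linearly independent at every point, because their pullbacks are and $\beta$ is surjective. This defines $E_a$.

By the description of $T_h\cH$, the differential of $\ev$ identifies $E/E_0$ on $\cH$ with $\Omega_\cH$, which is trivial. So $E/E_0$ is trivial on $N\setminus0$. Since $q\ge3$, we have $H^1(N\setminus0,\cO)=0$. Hence $E$ is trivial. By the same vanishing, a basis of $E=\fm/\fm^2$ lifts order by order to global coordinates of $J_\iota$. Now Proposition \ref{prop-criterion} applies.
\end{proof}

\begin{prop}\label{prop-q2}
If $q=2$, then $A$ is regular.
\end{prop}

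\begin{proof}
\emph{Step 1: reduction to an unramified surface.} The jet algebra of $\Sigma^\circ$ itself is $\cO[[\delta s,\delta t]]$, where $\delta s$ and $\delta t$ have positive weights. The map $g$ induces a homomorphism from $J_g$ to this algebra. It kills the normal coordinates of weight $\le0$. Indeed, suppose that their images lie in $(\delta s,\delta t)^e$. By Proposition \ref{prop-key} they define global sections of $\mathrm{Sym}^e\Omega_{\Sigma^\circ}$ of weight $\le0$, and these vanish.

Thus each formal germ of $\Sigma^\circ$ maps into a smooth formal surface in $\cU$. Since $g$ is finite, every branch of its image is smooth. So the normalization $\cZ$ of the image is smooth and unramified over $\cU$. Its conormal bundle pulls back under $g$ to the span of the $dz_i$ with $w_i\le0$.

The quotient $[\cZ/\Gm]$ is a smooth proper Deligne--Mumford curve. It is dominated by the simply connected weighted projective line $\PP(1,\ell)=[\Sigma^\circ/\Gm]$. By Behrend and Noohi \cite{BN}, a simply connected Deligne--Mumford curve is a disc, a plane or a weighted projective line $\PP(a,b)$. So the universal cover of $[\cZ/\Gm]$ is some $\PP(a,b)$, and $\PP(1,\ell)$ maps onto it. The $\Gm$-torsor $\cZ$ pulls back to the torsor of $\cO(e)$ for some $e>0$.

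We multiply the weights on $Y$ by $e$, and now give $s$ and $t$ the weights $a$ and $b$. We obtain an \'etale equivariant map $\Sigma^\circ\to\cZ$, and hence an unramified equivariant surface $\iota\colon\Sigma^\circ\to\cU$. Its conormal bundle is nef on $\PP(a,b)$, since it is so on $\PP(1,\ell)$. That is, it has a homogeneous basis of weights $w_i\le0$.

\emph{Step 2: the formal neighborhood is trivial.} Let $\mathcal I$ be the ideal of $\Sigma^\circ$ in its formal neighborhood along $\iota$. The groups $H^1(\Sigma^\circ,\mathcal I^j/\mathcal I^{j+1})$ have negative weights. So $s$ and $t$ lift to homogeneous functions on the formal neighborhood. Its structure sheaf is then $\cO[[x]]$ over $\{s\ne0\}$ and $\cO[[x']]$ over $\{t\ne0\}$. As before we can arrange that
\[
x_i'=x_i+\sum_{|\alpha|\ge2}c_{i\alpha}(s,t)x^\alpha,\qquad c_{i\alpha}\in\Pi,
\]
with $x_i$ and $x_i'$ homogeneous of weight $w_i$.

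The algebra $J_\iota$ has coordinates $(\delta s,\delta t,x)$ and $(\delta s,\delta t,x')$. The transition is obtained by substituting $s+\delta s$ and $t+\delta t$ in the $c_{i\alpha}$. These coordinates are normal, since $\Pi$ is stable under differentiation. If $c_{i\alpha}\neq0$, then its weight $w_i-w\cdot\alpha$ is negative, contradicting Proposition \ref{prop-key}. Hence $x=x'$ and $J_\iota$ is trivial. Proposition \ref{prop-criterion} applies.
\end{proof}

Propositions \ref{prop-q3} and \ref{prop-q2} complete the proof of Theorem \ref{thm-main}.

\section{NCCRs in characteristic zero}\label{sec-NCCR}

We now pass from varieties to complete local rings.

\begin{proof}[Proof of Theorem \ref{thm-NCCR}]
(2) Choose a coefficient field $k$ and a Noether normalization $P=k[[a_1,\dots,a_d]]\subset R$. The trace splits $R\subset S$, so $R$ and $S/R$ are free $P$-modules. By N\'eron--Popescu desingularization \cite{Po}, $P$ is a filtered colimit of smooth $k[a]$-algebras. Hence $R\subset S$ is the base change of an extension $\mathcal R\subset\mathcal S$ of finite free algebras over a smooth $k[a]$-algebra $Q$.

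Complete at the image of the closed point of $\Spec P$. The map $\hat Q\to P$ is surjective, and its kernel is generated by a regular sequence $\mathbf t$. We have $\hat{\mathcal S}/(\mathbf t)=S$. So $\hat{\mathcal S}$ is regular, and $\mathbf t$ is part of a regular system of parameters of it. The ring $\hat{\mathcal R}$ is CM and $\hat{\mathcal R}/(\mathbf t)=R$. Its singular locus meets $\Spec R$ inside the singular locus of $R$, so it has codimension $\ge2$. Hence $\hat{\mathcal R}$ is normal.

Theorem \ref{thm-main} applies to $\Spec\mathcal S\to\Spec\mathcal R$ near the chosen point. It gives a regular quasi-\'etale Galois cover $\mathcal T$ of $\hat{\mathcal R}$, with group $G$. By purity, $\mathcal T$ embeds in $\hat{\mathcal S}$ and is \'etale over the regular locus of $\hat{\mathcal R}$. The elements $\mathbf t$ are linearly independent in the cotangent space of $\hat{\mathcal S}$, hence in that of $\mathcal T$. So $T=\mathcal T/(\mathbf t)$ is regular. We have $T^G=R$, and $G$ acts freely over the regular locus of $R$. The map $T\to S$ is finite, hence injective, and $S$ is free over $T$ since both rings are regular. Therefore $\End_R(S)$ is a matrix ring over $\End_R(T)\cong T*G$.

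(1) Let $k$ be a coefficient field and put $R'=R\hat\otimes_k\bar k$. The map $R\to R'$ is regular and faithfully flat. So $R'$ is normal, and $S\otimes_RR'$ is a finite product of regular covers of $R'$. Apply (2) to each factor. The ring $T$ is the same for all factors, being the largest quasi-\'etale cover of $R'$. So $\End_R(S)\otimes_RR'$ is a matrix ring over $T*G$. In particular $\End_R(S)$ is CM, and Theorem \ref{thm-Yasuda} applies.
\end{proof}

\section{Counterexamples in positive characteristic}\label{sec-positive}

Let $k$ be algebraically closed of characteristic $p>0$. For $g\in k[x_1,\dots,x_{d-2}]$ without constant term, put
\[
R=k[[u,v,x,z]]/(z^p-uv-g)\ \subset\ S=k[[u^{1/p},v^{1/p},x^{1/p}]].
\]
The hypersurface $R$ is regular outside $u=v=0$, so it is normal. The monomial $(uv)^{p-1}$ occurs in $(z^p-uv-g)^{p-1}$. By Fedder's criterion, $R\subset R^{1/p}$ splits. Since $S\subset R^{1/p}$, the extension $R\subset S$ is pure.

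\begin{proof}[Proof of Theorem \ref{thm-positive}]
Adjoining a variable to both rings replaces $\End_R(S)$ by a power series ring over it. So it suffices to treat $d=3$ in (1) and $d=4$ in (2). Fix $m\ge4$ prime to $p$.

(1) Take $g=x_1^m$. Let $R_0\subset S_0$ be the corresponding local rings of the algebraic varieties, before completion. Then $R_0$ has an isolated singularity. It is factorial by Nagata's criterion, since $u$ is prime and $R_0[1/u]$ is a localization of a polynomial ring. Dao \cite{Dao} proved that an equicharacteristic three-dimensional local hypersurface with an isolated singularity and torsion class group has no NCCR. If $\End_R(S)$ were CM, it would be a NCCR by Theorem \ref{thm-Yasuda}. Then so would be $\End_{R_0}(S_0)$, a contradiction.

(2) Take $g=x_1^m+x_2^m$. We use the obstruction from Grothendieck groups studied in \cite{DITV}. Suppose that $\Lambda=\End_R(S)$ has finite global dimension. Then $G_0(\Lambda)$ is generated by the finitely many indecomposable projective modules. By purity $R=e\Lambda e$ for an idempotent $e$, and $M\mapsto eM$ induces a surjection $G_0(\Lambda)\to G_0(R)$. So $G_0(R)$ is finitely generated.

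Let $R_1=k[[x_1,x_2,z]]/(z^p-g)$, a normal surface singularity. By Kn\"orrer periodicity \cite{Kn,So}, the stable categories of CM modules over $R$ and over $R_1$ are equivalent as triangulated categories. Hence
\[
G_0(R)/\mathbb Z[R]\cong G_0(R_1)/\mathbb Z[R_1],
\]
and the right side surjects onto $\Cl(R_1)$. This class group is killed by $p$, since $R_1$ is purely inseparable of degree $p$ over $k[[x_1,x_2]]$. So it is finite. A complete normal surface singularity with algebraically closed residue field and finite class group is rational \cite[Theorem 17.4]{Li}. But $R_1$ is quasi-homogeneous with nonnegative $a$-invariant, because $1/p+2/m\le1$. So it is not rational, a contradiction.
\end{proof}

\end{document}
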